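\documentclass[11pt,a4paper,twoside]{amsart}
\usepackage{amssymb}

\newtheorem{theo}{\bf Theorem}[section]
\newtheorem{lemma}[theo]{\bf Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{Sweep maps and a Ray--Knight theorem for L\'evy processes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{lattice path; sweep map; local time; L\'evy process}
\subjclass{Primary: 60G51, 60J55; Secondary: 05A19, 60C05}

\begin{abstract}
The sweep map sorts the steps of a lattice path by the levels at which they start. Thomas and Williams proved that it is a bijection. Its counterpart for Brownian motion is Jeulin's form of the Ray--Knight theorem.

We prove the counterpart for every L\'evy process with a Gaussian part or infinitely many jumps. The jumps may go both ways. The swept path is distributed as the Vervaat transform, and the occupation measure is the unique solution of an explicit equation driven by the swept path. For the symmetric stable process of index $\alpha<2$, the sweep map is invertible precisely when $\alpha\le1/2$.
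\end{abstract}

\maketitle

\section{Introduction}
\noindent
A {\em step} is a pair $(y,z)$ of real numbers, thought of as a move from level $y$ to level $z$. It {\em crosses} the level $x$ if $y\le x<z$ or $z\le x<y$. Its {\em overshoot} $o_x(y,z)$ is $|z-x|$ if it crosses $x$, and zero otherwise. Example: The closed walk
$$0\to3\to6\to4\to2\to0$$
has total overshoot $3,1,4,2$ on the intervals $[0,2)$, $[2,3)$, $[3,4)$, $[4,6)$, and
$$0\to3\to1\to4\to2\to0$$
is again a closed walk with increments $+3$ and $-2$. It arises by sorting the increments of the first walk by their starting levels, an operation known as the {\em sweep map}. We will see that the same thing happens in continuous time.

Let $X=(X_t)_{0\le t\le1}$ be a real L\'evy process with $X_0=0$ and Gaussian coefficient $\sigma^2$. Throughout we assume that $\sigma>0$ or that the L\'evy measure is infinite. Equivalently, the law of $X_t$ has no atoms for $t>0$ \cite[Theorem~27.4]{sato}. Close the path by a jump from $X_1$ to $0$, and regard all its jumps, including this {\em closing jump}, as steps.

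Write $|\cdot|$ for Lebesgue measure. The occupation measure of $X$, its distribution function and its quantile function are
$$\mu(B)=|\{t:X_t\in B\}|,\qquad A(x)=\mu(-\infty,x],\qquad Q(u)=\inf\{x:A(x)>u\}.$$
The density $\ell$ of $\mu$, when it exists, is the {\em local time}. It does exist if $\sigma>0$. The total overshoot of the path is
$$Y(x)=\frac{\sigma^2}2\,\ell(x)+\sum_{\text{jumps }(y,z)}o_x(y,z),$$
where the first term is omitted if $\sigma=0$.

Let $\rho$ be the time at which the infimum of $X$ is attained, as a value or as a left limit. Reading the closed path from there gives its {\em Vervaat transform} \cite{vervaat},
$$V_u=X_{(\rho+u)\bmod1}-\inf X\quad(0\le u<1),\qquad V_1=0,$$
which makes the closing jump at time $1-\rho$. Here is our first result.

\begin{theo}\label{th:law}
Almost surely $Y$ agrees almost everywhere with a c\`adl\`ag function, again denoted by $Y$. Put
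$$\xi_u=Y(Q(u))\quad(0\le u<1),\qquad\xi_1=0,\qquad\tau=A(X_1).$$
Then $(\xi,\tau)$ has the same law as $(V,1-\rho)$.
\end{theo}

We call $(\xi,\tau)$ the {\em sweep} of $X$. Since $(V,1-\rho)$ is just $X$ cut and reassembled, the theorem says that sweeping preserves the law of the process. In particular $\sup Y$ is distributed as $\sup X-\inf X$, and $\int_0^1Y(X_t)\,dt$ is distributed as $\int_0^1X_t\,dt-\inf X$.

Our second result recovers the local time from the sweep. For a c\`adl\`ag function $F$ on $[0,1]$, put $F_{0-}=0$, $F([0,u])=F_u$ and $F([0,u))=F_{u-}$, and extend $F(\cdot)$ additively to finite unions of intervals. Write $\Delta_u=\xi_u-\xi_{u-}$.

A {\em height function} is a strictly increasing function $h:[0,1]\to\R$. To fix values that will not matter, we ask that at times with $\Delta_u=0$ it be continuous from the right (from the left if $u=1$). The {\em jumps of $h$} are the steps $(h_u,h_u+\Delta_u)$ with $\Delta_u\ne0$. Let $\mu_h$ be the image of Lebesgue measure under $h$. We say that $h$ is {\em balanced} if
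\begin{equation}\label{eq:balance}
\xi(\{h\le x\})=\frac{\sigma^2}2\,\frac{d\mu_h}{dx}(x)+\sum_uo_x(h_u,h_u+\Delta_u)
\end{equation}
for almost every $x$. If $\sigma>0$ this includes the requirement that $\mu_h$ be absolutely continuous. If $\sigma=0$ the first term on the right is omitted.

\begin{theo}\label{th:unique}
Almost surely there is exactly one balanced height function with $h_\tau+\Delta_\tau=0$. It satisfies $\mu_h=\mu$, and its jumps are those of the closed path $X$.
\end{theo}

Together the two theorems describe the law of the whole local time profile: drive equation~\eqref{eq:balance} by the Vervaat transform and take the unique solution.

Example: For standard Brownian motion only the closing jump is present, and the equation reads
$$\tfrac12A'(x)=\xi_{A(x)}-o_x(X_1,0).$$
This is the Ray--Knight theorem at a fixed time, written as a time change. When there are jumps in both directions, the equation at level $x$ involves levels both above and below $x$, so it cannot be solved level by level.

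The combinatorial side of the story begins with Sj\"ostrand's proof~\cite{sjostrand} of the Loehr--Warrington $10^n$ conjecture. He recorded a closed walk in the alphabet $\{+a,-b\}$ by a balanced weight function, which is a discrete local time, and read this function from the bottom up as a sequence of freely chosen laps. Loehr and Warrington~\cite{lw} applied such weight functions to partition statistics. With Armstrong~\cite{alw} they introduced the general sweep map and conjectured that it is bijective, and Thomas and Williams~\cite{tw} proved this.

On the probabilistic side, the theorems of Ray~\cite{ray} and Knight~\cite{knight} were put in time-change form by Jeulin~\cite{jeulin}; see also Leuridan~\cite{leuridan}. Assaf, Forman and Pitman~\cite{afp} studied the sweep of a simple walk under the name of the quantile transform, and proved the identity of Theorem~\ref{th:law} for Brownian motion. Bertoin~\cite{bertoin} sorted the increments of a L\'evy process into two classes, according to the sign of the process; after time reversal this corresponds to looking at the single level $X_1$.

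In the presence of jumps the local time is no longer a Markov process in the level~\cite{ek93}. If all jumps go the same way there is still a branching structure~\cite{lambert}, and Xu~\cite{xu} has found stochastic Volterra equations in the stable case. For jumps in both directions, the general descriptions known to us are the isomorphism theorems~\cite{ekmrs,ek09}, which identify the law of the local time after an independent field has been added. We know of no earlier equation that determines it.

We begin with the bijection for finite walks, and pass to the limit to get Theorem~\ref{th:law} and the existence of $h$. Most of the work then goes into uniqueness. The closing section asks whether the sweep determines the path itself, and finds a threshold at stable index $1/2$.

\section{The discrete construction}
Take $n+1$ labelled real numbers with sum zero, and assume that they are {\em generic}: no nonempty proper subset has sum zero. A cyclic order of these numbers defines a closed walk, unique up to translation, which visits $n+1$ distinct levels. There are two natural ways to list its increments. The {\em rotation} lists them in the order of the walk, starting from the lowest level. The {\em sweep} lists them by increasing starting level.

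One checks that
$$o_x(y,z)=(z-y)\,1_{y\le x}-\bigl(\min(z,x)-\min(y,x)\bigr).$$
The last bracket telescopes around a closed walk, so
\begin{equation}\label{eq:discrete}
\sum_{\text{steps }(y,z)}o_x(y,z)=\sum_{\text{steps with }y\le x}(z-y).
\end{equation}
Thus the total overshoot runs through the partial sums of the sweep, as it did in our first example. Call a list {\em positive} if all its nonempty proper initial sums are positive.

\begin{lemma}\label{lm:sweep}
Both the rotation and the sweep are bijections from cyclic orders to positive lists.
\end{lemma}
\begin{proof}
For the rotation this is clear. The sweep is positive by~\eqref{eq:discrete} and genericity, so it suffices to show that it is injective.

Suppose that two walks have the same sweep $w_0,\dots,w_n$. Let their levels be $h_0<\dots<h_n$ and $\tilde h_0<\dots<\tilde h_n$. Let $\pi(i)$ and $\tilde\pi(i)$ be the indices of the steps that follow step $i$ in the two walks. Then $h_{\pi(i)}=h_i+w_i$ and $\tilde h_{\tilde\pi(i)}=\tilde h_i+w_i$. Subtract, square and sum to get
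$$\sum_ih_{\pi(i)}\tilde h_{\tilde\pi(i)}=\sum_ih_i\tilde h_i.$$
The equality case of the rearrangement inequality gives $\pi=\tilde\pi$.
\end{proof}

This lemma is not new. It is the generic case of the theorem of Thomas and Williams, and it can also be read off from the type~A case of Waldspurger's decomposition of the cone spanned by the positive roots~\cite{waldspurger}. That sorting does not increase Euclidean distance was used in a related setting in~\cite{mtw}. We gave the proof because it is the model for Section~\ref{sec:unique}.

Now let $W^n$ be the closed walk $X_0\to X_{1/n}\to\dots\to X_1\to X_0$. Turn its rotation and its sweep into step functions $V^n$ and $\xi^n$ that start from $0$ and make their $n+1$ steps at the times $0,1/n,\dots,1$. Let $\theta^n$ and $\tau^n$ be the times at which they make the closing step. The increments of $W^n$ are almost surely generic. Given the set of the first $n$ of them, all $n!$ cyclic orders are equally likely. Hence Lemma~\ref{lm:sweep} gives
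\begin{equation}\label{eq:samelaw}
(\xi^n,\tau^n)\ \text{has the same law as}\ (V^n,\theta^n).
\end{equation}

We also need a version of genericity in continuous time. A time is {\em special} for a c\`adl\`ag function on $[0,1]$ if it is $0$, $1$, a jump time or a local minimum.

\begin{lemma}\label{lm:generic}
The following hold almost surely.
\begin{enumerate}
\item[(a)] The measure $\mu$ has no atoms, the time $\rho$ is unique, and $X$ and $V$ have only countably many special times.
\item[(b)] If $U$ is a finite union of intervals whose endpoints are special for $X$, and $|U|>0$, then $X(U)\ne0$.
\item[(c)] If $U$ is a finite union of intervals whose endpoints are special for $V$, and $0<|U|<1$, then $V(U)\ne0$.
\item[(d)] No jump of the closed path $X$ ends where another one starts.
\end{enumerate}
\end{lemma}
\begin{proof}
We use repeatedly that the increment of $X$ over a fixed interval has no atoms and is independent of the increments outside it.

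Since $P(X_s=X_t)=0$ for $s\ne t$, the measure $\mu$ has no atoms. The infima of $X$ over two disjoint closed intervals with rational endpoints are almost surely different. So on every such interval the infimum is attained at one time only. This proves~(a).

For (b), surround each endpoint $t\in(0,1)$ of $U$ by a short rational interval $K_t$. Choose these disjoint from each other and from some rational interval $K\subset U$, and so that $t$ is either the time of the largest jump in $K_t$ or the time of the minimum on $K_t$. Then $X(U\cap K_t)$ is one of finitely many functions of the increments in $K_t$. Therefore $X(U)=X(K)+Z$, where the pair $(K,Z)$ belongs to a fixed countable family and $Z$ is independent of $X(K)$. Each such sum is almost surely nonzero.

For (c), note that $V([0,1])=0$. So we may replace $U$ by its complement and assume that it avoids the closing jump. Rotating back reduces (c) to~(b). Finally, (d) is (b) for the interval between the two jumps.
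\end{proof}

\section{The limit}\label{sec:limit}
In this section we prove Theorem~\ref{th:law} and the existence part of Theorem~\ref{th:unique}. We extend $V$, $V^n$ and $\xi^n$ by zero to $[-1,2]$ and use the Skorokhod topology there, so that jumps at the times $0$ and $1$ are free to move.

\vskip3mm
{\em Convergence.}
Viewed as a step function, $W^n$ tends to $X$ almost surely. Its lowest level tends to $\inf X$ and is visited at a time tending to $\rho$. If $X$ jumps at $\rho$, that time is eventually on the lower side of the jump. It follows that $(V^n,\theta^n)\to(V,1-\rho)$ almost surely. By~\eqref{eq:samelaw}, the pair $(\xi^n,\tau^n)$ has the same limit in law.

Let $Y^n(x)$ be the total overshoot of $W^n$, and define the finite measures
$$\kappa^n(dx)=Y^n(x)\,dx,\qquad\kappa(dx)=\frac{\sigma^2}2\,\mu(dx)+\sum_{\text{jumps }(y,z)}o_x(y,z)\,dx.$$
For $f\in C^2$, Taylor's formula reads
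\begin{equation}\label{eq:taylor}
\int f''(x)\,o_x(y,z)\,dx=f(z)-f(y)-f'(y)(z-y).
\end{equation}
Apart from the closing step, which contributes equally to $\kappa^n$ and $\kappa$, the integral $\int f''\,d\kappa^n$ is therefore
$$f(X_1)-f(0)-\sum_{j<n}f'(X_{j/n})\bigl(X_{(j+1)/n}-X_{j/n}\bigr).$$
The sum tends in probability to $\int f'(X_{t-})\,dX_t$. By It\^o's formula and~\eqref{eq:taylor}, $\kappa^n\to\kappa$ weakly in probability.

The sequence $(W^n,\kappa^n,\xi^n,\tau^n)$ is thus tight. After passing to a subsequence and applying Skorokhod's representation theorem, we may assume that it converges almost surely to $(X,\kappa,\xi,\tau)$. Here $(\xi,\tau)$ is some pair with the law of $(V,1-\rho)$, and it remains to identify it.

\vskip3mm
{\em The height function.}
Fix an outcome. Choose time changes $\lambda_n$ tending uniformly to the identity such that $\xi^n\circ\lambda_n\to\xi$ uniformly. Let $h^n(j/n)$ be the level at which the step that $\xi^n$ makes at time $j/n$ starts in $W^n$, and extend $h^n$ to a nondecreasing step function on $[-1,2]$. By Helly's theorem, $h^n\circ\lambda_n$ converges pointwise along a further subsequence. Let $h$ be the limit, restricted to $[0,1]$.

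The empirical distribution of the levels of $W^n$ tends to $\mu$, so $\mu_h=\mu$. As $\mu$ has no atoms, $h$ is strictly increasing. Moreover $A(h_u)=u$, and $Q(u)=h_{u+}$ for $u<1$.

Take $\varepsilon>0$ different from all jump sizes. The steps of $W^n$ that are longer than $\varepsilon$ converge to the jumps of the closed path $X$ that are longer than $\varepsilon$. For large $n$ these steps appear in $\xi^n$ exactly at the times $\lambda_n(u)$ with $|\Delta_u|>\varepsilon$, so they also converge to the steps $(h_u,h_u+\Delta_u)$. Hence $h$ and the closed path $X$ have the same jumps. Following the closing step we get $(h_\tau,h_\tau+\Delta_\tau)=(X_1,0)$, and so $\tau=A(X_1)$.

\vskip3mm
{\em The equation.}
Take a level $x$ at which no jump starts, and put $u=A(x)$. By~\eqref{eq:discrete}, $Y^n(x)=\xi^n_{v_n}$, where $v_n$ is the time of the last step that starts at or below $x$ (and $v_n=-1/n$ if there is none). We have $v_n\to u$.

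If $\Delta_u=0$, it follows that $Y^n(x)\to\xi_u$. If $\Delta_u\ne0$ and $h_u<x$, then eventually $v_n\ge\lambda_n(u)$ and the limit is again $\xi_u$. If $\Delta_u\ne0$ and $h_u>x$, then eventually $v_n<\lambda_n(u)$ and the limit is $\xi_{u-}$. In every case $Y^n(x)\to\xi(\{h\le x\})$. The functions $Y^n$ are uniformly bounded and vanish outside a common interval, so
$$\kappa(dx)=\xi(\{h\le x\})\,dx.$$

This says that $h$ satisfies~\eqref{eq:balance} and that $Y(x)=\xi(\{h\le x\})$ almost everywhere. The right-hand side is c\`adl\`ag in $x$. At $x=Q(u)=h_{u+}$ it equals $\xi([0,u])=\xi_u$. So $(\xi,\tau)$ is the sweep of $X$, and Theorem~\ref{th:law} is proved. Changing $h$ at countably many times with $\Delta_u=0$ makes it a height function with all the properties claimed in Theorem~\ref{th:unique}.

\section{The uniqueness}\label{sec:unique}
The three lemmas in this section are deterministic. In them $\xi$ is any nonnegative c\`adl\`ag function on $[0,1]$ with $\xi_1=0$.

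Let $h$ be balanced. The left-hand side of~\eqref{eq:balance} is bounded and has bounded support. Integrating, we find that
\begin{equation}\label{eq:energy}
\int\xi(\{h\le x\})\,dx=E,\qquad\text{where }E=\frac12\Bigl(\sigma^2+\sum_u\Delta_u^2\Bigr)<\infty.
\end{equation}
The point is that $E$ does not depend on $h$.

A {\em cut} of $h$ is a pair $(I,x)$, where $I$ is an initial segment of $[0,1]$ with $h\le x$ on $I$ and $h\ge x$ off $I$. Put
$$J_h(I,x)=\sum_{u\in I}(h_u+\Delta_u-x)^++\sum_{u\notin I}(x-h_u-\Delta_u)^+.$$
For $I=\{h\le x\}$ this is the sum in~\eqref{eq:balance}.

\begin{lemma}\label{lm:cut}
If $h$ is balanced, then $\xi(I)\ge J_h(I,x)$ for every cut.
\end{lemma}
\begin{proof}
Since $h$ is strictly increasing, $I$ is $\{h\le x\}$ or $\{h<x\}$. Accordingly, let $x_n\downarrow x$ or $x_n\uparrow x$ through levels at which~\eqref{eq:balance} holds. The sets $I_n=\{h\le x_n\}$ tend monotonically to $I$, so $\xi(I_n)\to\xi(I)$. Now apply Fatou's lemma to the inequality $\xi(I_n)\ge J_h(I_n,x_n)$.
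\end{proof}

Let $R_h$ be the closure of the range of $h$, and call the components of its complement {\em gaps}. A level $x$ is {\em flat} for $h$ if only finitely many jumps of $h$ cross it, as many upwards as downwards, and their total overshoot is $\xi(\{h\le x\})$.

\begin{lemma}\label{lm:flat}
Let $h$ be balanced.
\begin{enumerate}
\item[(a)] If $x$ is flat, then the time $|\{h\le x\}|$ is special for $\xi$.
\item[(b)] Every jump of $h$ ends in $R_h$, and every level in a gap is flat.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $u=|\{h\le x\}|$. We may assume that $0<u<1$ and $\Delta_u=0$. The jumps that cross $x$ upwards occur at times before $u$, and those that cross downwards at times after $u$. Let $z_1,\dots,z_p$ and $z_1',\dots,z_p'$ be their respective endpoints. Then $\xi_u=\sum z_i-\sum z_i'$. For $v$ near $u$, Lemma~\ref{lm:cut} applied to the cut $([0,v],h_v)$ gives
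$$\xi_v\ge\sum_i(z_i-h_v)+\sum_i(h_v-z_i')=\xi_u.$$
So $u$ is a local minimum.

(b) On a gap the set $I=\{h\le x\}$ is constant and $\mu_h$ vanishes. So $J_h(I,x)=\xi(I)$ for almost every $x$ in the gap, and by convexity for every such $x$. Each term of $J_h(I,x)$ is convex in $x$, so each must be affine on the gap. This means that no jump ends there. A jump that crosses one level of the gap therefore crosses all of them, and there are only finitely many such jumps. Since the slopes add up to zero, as many go up as down.
\end{proof}

The next lemma replaces the rearrangement inequality.

\begin{lemma}\label{lm:two}
Let $h$ and $\tilde h$ be balanced. Then $k=(h+\tilde h)/2$ is balanced, and there is a Lipschitz function $g:\R\to\R$ with $\tilde h-h=2g\circ k$ such that
\begin{enumerate}
\item[(a)] $g$ takes the same value at both ends of every jump of $k$,
\item[(b)] $g'=0$ at almost every level that is not flat for $k$.
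\end{enumerate}
\end{lemma}
\begin{proof}
As $h$ and $\tilde h$ both increase, the rule $g(k_u)=(\tilde h_u-h_u)/2$ defines a $1$-Lipschitz function on the range of $k$. Extend it to a bounded $1$-Lipschitz function on $\R$. Then
$$a(r)=r-g(r)\qquad\text{and}\qquad b(r)=r+g(r)$$
are nondecreasing maps onto $\R$, with $h=a\circ k$ and $\tilde h=b\circ k$. Put $I_r=\{k\le r\}$. Then $(I_r,a(r))$ is a cut of $h$ and $(I_r,b(r))$ is a cut of $\tilde h$. Write
$$\eta(r)=\xi(I_r),\qquad J(r)=J_h(I_r,a(r)),\qquad\tilde J(r)=J_{\tilde h}(I_r,b(r)).$$

If $\sigma=0$, put $\beta=0$. If $\sigma>0$, then $\mu_h$ and $\mu_{\tilde h}$ have bounded densities by~\eqref{eq:balance}. So the function
$$m(r)=|I_r|=\mu_h(-\infty,a(r)]=\mu_{\tilde h}(-\infty,b(r)]$$
is Lipschitz, and $m'=0$ almost everywhere on the set where $a'b'=0$. In this case put $\beta=\sigma^2m'/2$. In both cases $\int\beta=\sigma^2/2$.

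\vskip3mm
{\em Two inequalities.}
With the convention $0/0=0$, we claim that almost everywhere
\begin{equation}\label{eq:ineq}
\eta\ge J+\beta/a',\qquad\eta\ge\tilde J+\beta/b',
\end{equation}
with equality in the first where $a'>0$ and in the second where $b'>0$. Indeed, $a'=0$ almost everywhere on the preimage of any null set. So for almost every $r$ with $a'(r)>0$, equation~\eqref{eq:balance} holds at $x=a(r)$ and the density of $\mu_h$ there is given by the chain rule. For such $r$ we also have $I_r=\{h\le a(r)\}$, and the first equality follows. Where $a'=0$ we use Lemma~\ref{lm:cut}. The same argument applies to $b$.

By~\eqref{eq:energy} and a change of variables, $\int\eta a'=\int\eta b'=E$. Now multiply the inequalities~\eqref{eq:ineq} by the {\em opposite} derivatives, add and integrate:
\begin{equation}\label{eq:cross}
2E\ \ge\ \int\bigl(Jb'+\tilde Ja'\bigr)\,dr+\int\beta\Bigl(\frac{b'}{a'}+\frac{a'}{b'}\Bigr)dr.
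\end{equation}
The second integral is at least $\sigma^2$, with equality only if $a'=b'=1$ almost everywhere on $\{\beta>0\}$.

Consider the contribution to the first integral of a jump with $\Delta=\Delta_u>0$. The functions
$$p(r)=h_u+\Delta-a(r),\qquad q(r)=\tilde h_u+\Delta-b(r)$$
are nonincreasing and equal $\Delta$ at $r=k_u$. The contribution is
$$\int_{k_u}^\infty\bigl(p^+|q'|+q^+|p'|\bigr)\,dr.$$
Until one of $p$ and $q$ reaches zero, the integrand is $-(pq)'$, which gives $\Delta^2$. The rest of the integral is positive if one of them becomes negative while the other is still positive. Now $p+q=0$ at $r=k_u+\Delta$. So the contribution is at least $\Delta^2$, with equality only if $p=q=0$ there, that is, only if $g(k_u+\Delta)=g(k_u)$. Negative jumps are symmetric.

\vskip3mm
{\em The equality case.}
We have shown that the right-hand side of~\eqref{eq:cross} is at least $\sum\Delta_u^2+\sigma^2=2E$. So equality holds at every stage. This proves~(a), and it shows that $g'=0$ almost everywhere on $\{\beta>0\}$. It also gives equality in the first part of~\eqref{eq:ineq} where $b'>0$, and in the second where $a'>0$. Since $a'+b'=2$, we conclude that almost everywhere
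\begin{equation}\label{eq:equal}
\eta=J+\beta=\tilde J+\beta.
\end{equation}

Put $z_u=k_u+\Delta_u$, and let $C(r)$ be the set of times $u$ such that $(k_u,z_u)$ crosses $r$. By (a) we have $h_u+\Delta_u=a(z_u)$ and $\tilde h_u+\Delta_u=b(z_u)$. Hence
$$J(r)=\sum_{u\in C(r)}|a(z_u)-a(r)|,\qquad\tilde J(r)=\sum_{u\in C(r)}|b(z_u)-b(r)|.$$
The mean of these sums is $\sum_uo_r(k_u,z_u)$. Averaging the two equations in~\eqref{eq:equal} thus shows that $k$ is balanced.

Almost every level $r$ that is not flat for $k$ is of one of three kinds. First, $\beta(r)$ may be positive, a case we have already settled. Second, $C(r)$ may be infinite. Then $r$ lies in arbitrarily short intervals with the same value of $g$ at both ends, so $g'(r)=0$ if the derivative exists. Third, $C(r)$ may be finite, with different numbers of jumps going up and down. Then the equation $J(r)=\tilde J(r)$ reads
$$g(r)\sum_{u\in C(r)}\sgn\Delta_u=\sum_{u\in C(r)}g(z_u)\sgn\Delta_u.$$
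It confines $g(r)$ to a fixed countable set, and $g'=0$ almost everywhere on the preimage of a countable set. This proves~(b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:unique}]
Let $h$ be the height function from Section~\ref{sec:limit}, and let $\tilde h$ be any other balanced one. Take $k$ and $g$ as in Lemma~\ref{lm:two}, and write $R=R_k$. It suffices to show that $g$ is constant on $R$, since the normalization at $\tau$ then forces $\tilde h=h$.

By Theorem~\ref{th:law}, what Lemma~\ref{lm:generic} says about $V$ holds for $\xi$. In particular there are only countably many special times. For each time $u$, at most three points $r\in R$ have $|\{k\le r\}|=u$, namely $k_{u-}$, $k_u$ and $k_{u+}$. So by Lemma~\ref{lm:flat}(a) only countably many points of $R$ are flat. Hence $g'=0$ almost everywhere on $R$, and $g(R)$ is a null set.

Suppose that $g$ is not constant on $R$. Then some number $c\notin g(R)$ splits $R$ into two nonempty compact sets
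$$R_+=R\cap\{g>c\},\qquad R_-=R\cap\{g<c\}.$$
By Lemmas~\ref{lm:flat}(b) and~\ref{lm:two}(a), every jump of $k$ has both ends in $R_+$ or both ends in $R_-$. Only finitely many gaps have one end in each set. So $U=k^{-1}(R_+)$ is a finite union of intervals, and by Lemma~\ref{lm:flat} their endpoints are special. Both $U$ and its complement are nonempty.

Choose a smooth function $f$ with $f(r)=r$ near $R_+$ and $f(r)=0$ near $R_-$. Multiply equation~\eqref{eq:balance} for $k$ by $f''$ and integrate. The right-hand side gives zero, by~\eqref{eq:taylor} and because $f''$ vanishes on $R$. On the left, a bounded gap $(r_1,r_2)$ contributes $f'(r_2)-f'(r_1)$ times the constant value of $\xi(\{k\le r\})$ on it, and the unbounded gaps contribute nothing. The total is $-\xi(U)$. Thus $\xi(U)=0$, and Lemma~\ref{lm:generic}(c) shows that $U$ or its complement is finite.

Then one of the sets $R_\pm$ consists of finitely many isolated points $k_u$. By our continuity convention, a jump starts at each of them. It must end at another one, say $k_u+\Delta_u=k_v$. Since $g(k_u)=g(k_v)$, we get $h_u+\Delta_u=h_v$. But the jumps of $h$ are those of the closed path $X$, so this contradicts Lemma~\ref{lm:generic}(d).
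\end{proof}

\section{What if we want the whole path back?}
For finite walks the sweep map is a bijection. In the limit it still preserves the law, but it may forget the order in which the levels were visited. For Brownian motion it does, since the local time does not determine the path~\cite{burglar}. Among stable processes both things happen.

\begin{theo}\label{th:stable}
Let $X$ be the symmetric stable process of index $0<\alpha<2$. The sweep map is injective on a set of probability one if and only if $\alpha\le1/2$.
\end{theo}
\begin{proof}
Let $\Theta(X)$ consist of $\mu$, $X_1$ and the collection of steps $(X_{t-},X_t)$ at jump times. The sweep is defined in terms of $\Theta(X)$, and by Theorem~\ref{th:unique} it determines $\Theta(X)$. So we may study $\Theta$ instead.

\vskip3mm
$\alpha\le1/2$: It is known that in this range $X$ almost surely takes no value twice \cite{taylor,fs}. Apply this to $X$ and to its time reversal, and use Lemma~\ref{lm:generic}(b) for pairs of jump times. We find that the sets $\{X_{t-},X_t\}$, $0\le t\le1$, are almost surely pairwise disjoint.

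Let $X$ and $X'$ be two such paths, continuous at time $1$, with $\Theta(X)=\Theta(X')$. For either path the union of these sets is the support $R$ of $\mu$. Define $T:R\to[0,1]$ by $T(X_{t-})=T(X_t)=t$. This function is continuous, because its graph is closed. The two paths have the same jumps, so $\phi(t)=T(X_t')$ is continuous and injective. As $\phi(0)=0$, it is increasing.

Computing $\mu\{T\le\phi(t)\}$ along $X$ gives $\phi(t)$, and computing it along $X'$ gives $t$. Hence $X_t'\in\{X_{t-},X_t\}$ for all $t$, and $X'=X$.

\vskip3mm
$\alpha>1/2$: We imitate a standard move on Euler tours. If a tour goes twice from one vertex to another, the two passages can be exchanged.

Let $S$ be the set of $s=(s_1,s_2,s_3,s_4)$ such that $s_1$, $s_2-s_1$, $s_3-s_2$ and $s_4-s_3$ all lie in $(0.19,0.21)$. Let $X^s$ be the path obtained from $X$ by exchanging the blocks of increments on $(s_1,s_2]$ and $(s_3,s_4]$. Call $s$ {\em good} if
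$$|X_{s_3}-X_{s_1}|<\varepsilon\qquad\text{and}\qquad|X_{s_4}-X_{s_2}|<\varepsilon,$$
and let $Z_\varepsilon$ be $\varepsilon^{-2}$ times the volume of the set of good $s\in S$. Stable densities are bounded, continuous and positive, so $\mathbb EZ_\varepsilon$ has a positive limit as $\varepsilon\to0$.

Next we bound the second moment. For $s,\tilde s\in S$, the increments $D_i=X_{\tilde s_i}-X_{s_i}$ are independent. Put $\delta_i=|\tilde s_i-s_i|$. If both $s$ and $\tilde s$ are good, then $|D_3-D_1|<2\varepsilon$ and $|D_4-D_2|<2\varepsilon$. By scaling, this has probability at most
$$C\varepsilon^2(\delta_1+\delta_3)^{-1/\alpha}(\delta_2+\delta_4)^{-1/\alpha}.$$
It does not involve the increments over $[0.25,0.35]$ and $[0.65,0.75]$. Given all the other increments, $s$ is good with probability at most $C\varepsilon^2$. Since $1/\alpha<2$, the displayed bound is integrable over $S\times S$. So $\mathbb EZ_\varepsilon^2$ stays bounded.

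Suppose that $\Theta$ is injective on a set of probability one. We may assume that the paths in this set have dense jump times and no two jumps of the same size. Choose a subset $K$ that is compact in the Skorokhod topology and so large that, for all small $\varepsilon$,
$$2\,\mathbb E[Z_\varepsilon;X\notin K]<\mathbb EZ_\varepsilon.$$
This is possible by the Cauchy--Schwarz inequality. The exchange, together with the corresponding change of $s$, preserves goodness and preserves the product of the law of $X$ with Lebesgue measure on $S$. Hence for each small $\varepsilon$ there are a path $X^\varepsilon\in K$ and a good $s$ with $(X^\varepsilon)^s\in K$.

Let $X$ and $X'$ be limits in $K$ of these two paths along a sequence $\varepsilon\to0$. The exchange moves each piece of the path by less than $2\varepsilon$ in level. So $\Theta(X)=\Theta(X')$, and thus $X=X'$. But $X'$ has a jump at a time in $(0.25,0.35)$, and by construction $X$ has a jump of the same size at a time after $0.6$. This is a contradiction.
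\end{proof}

\end{document}
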